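\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sv}[1]{\lVert #1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{The simplicial volume of fiber bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the question whether the simplicial volume of the total space of a
fiber bundle is at least the product of the simplicial volumes of fiber and
base. Our main result says that this holds for all bundles of given
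dimensions if and only if the fiber has dimension at most two or the base has
dimension at most three. In all other cases we construct smooth bundles whose
fiber and base have positive simplicial volume and whose total space is
inessential.

The same construction gives spin fiber bundles with a section, with
enlargeable fiber and base, and with a total space of positive scalar
curvature.
\end{abstract}

\maketitle

\section{Introduction and summary}

The simplicial volume $\sv{M}$ of a closed oriented manifold $M$ is the
infimum of $\sum_i |c_i|$ over all real singular cycles $\sum_i c_i\sigma_i$
representing the fundamental class. One of its basic properties, due to
Gromov \cite{Gromov}, is the estimate
\[
  \sv{F}\cdot\sv{B}\;\le\;\sv{F\times B}\;\le\;
  \binom{f+b}{b}\,\sv{F}\cdot\sv{B},
  \qquad f=\dim F,\quad b=\dim B .
\]
Much less is known if the product is replaced by a fiber bundle
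$F\to E\to B$. The upper bound fails, because there are hyperbolic
$3$-manifolds which fiber over the circle. The question whether the lower
bound
\begin{equation}\label{eq:HK}
   \sv{E}\;\ge\;\sv{F}\cdot\sv{B}
\end{equation}
persists goes back at least to Hoster and Kotschick \cite{HK}. They proved
\eqref{eq:HK} when the fiber is a surface, and hence whenever $\dim E\le 4$.
Their estimate was improved by Bucher \cite{Bucher}. To our knowledge it has
remained open whether \eqref{eq:HK} holds in general, and even whether
$\sv{F}>0$ and $\sv{B}>0$ imply $\sv{E}>0$.

We answer both questions in all dimensions. Unless stated otherwise,
manifolds are smooth, closed, connected and oriented, and bundles are smooth.

\begin{theorem}\label{main}
Let $f,b\ge 1$.
\begin{itemize}
\item[a)] If $f\ge 3$ and $b\ge 4$, there is a fiber bundle $F\to E\to B$
with $\dim F=f$ and $\dim B=b$ such that
\[
   \sv{F}>0,\qquad \sv{B}>0,\qquad \sv{E}=0 .
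\]
\item[b)] If $f\le 2$ or $b\le 3$, then \eqref{eq:HK} holds for every fiber
bundle $F\to E\to B$ with $\dim F=f$ and $\dim B=b$.
\end{itemize}
\end{theorem}

Thus \eqref{eq:HK} is true for $\dim E\le 6$. In every dimension
$\dim E\ge 7$ it is false, and it cannot be repaired by inserting a positive
constant. The case $f\le 2$ of part b) is the result of \cite{HK}. The new
cases of b) are $b=2$ and $b=3$.

Part a) rests on the following construction, which can be applied to an
arbitrary spin manifold of dimension at least three.

\begin{theorem}\label{technical}
Let $Y$ be a spin manifold of dimension $f\ge 3$, let $Z$ be a manifold of
dimension $b\ge 4$ and let $k\ge f$. Then there is a fiber bundle
\[
   F= Y\,\#\,k\,(S^1\times S^{f-1})\;\hookrightarrow\; E\;\to\; B
\]
with the following properties.
\begin{enumerate}
\item\label{item:base} There is a map $B\to Z$ of degree one, and
$\sv{B}=\sv{Z}$.
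\item\label{item:section} The bundle has a section with trivial normal
bundle.
\item\label{item:bordism} The classifying map $c\colon E\to K=K(\pi_1E,1)$ is
oriented bordant to a map $Y\times Z\to K$ which factors through the
projection onto $Z$.
\end{enumerate}
If $Z$ is spin, then $B$, $E$ and the bordism in \eqref{item:bordism} can be
taken to be spin.
\end{theorem}

By \eqref{item:bordism} we have $c_*[E]=0$ in $H_{f+b}(K;\Z)$, that is, $E$ is
\emph{inessential}. Since the statement holds on the level of bordism, it
also has a consequence for scalar curvature.

\begin{theorem}\label{psc}
For all $f\ge 3$ and $b\ge 4$ the bundle in Theorem \ref{main} a) can be
chosen so that it has a section, $F$ and $B$ are enlargeable spin manifolds,
and $E$ is a spin manifold carrying a metric of positive scalar curvature.
\end{theorem}

None of $F$, $B$ and $F\times B$ carries such a metric. Circle bundles of
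positive scalar curvature over enlargeable manifolds were found by Kumar and
Sen \cite{KS}. In Theorem \ref{psc} the fiber has positive simplicial volume
and, because of the section, it is $\pi_1$-injective.

The proof of Theorem \ref{technical} resembles an argument of Hanke, Schick
and Steimle \cite{HSS}, who showed that the $\hat A$-genus is not
multiplicative in bundles over spheres. The proofs have two ideas in common.
The first is to stabilize the fiber repeatedly, by an operation which keeps
the relevant invariant non-zero but moves an obstruction one step down a
finite filtration \cite[Section 5]{HSS}. In their case the operation is the
product with a manifold of Euler characteristic zero and non-zero
$\hat A$-genus, and the filtration comes from concordance theory. In our case
it is the attachment of a handle, one foot of which travels through $Y$ as we
move in the base. The simplicial volume of the fiber does not notice these
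handles, but $f$ of them kill the fundamental class of $Y$ in the homology of
$\pi_1E$. The second idea is to do surgery fiberwise along framed sections,
so that the construction applies to a given manifold and the total space is
controlled by a bordism \cite[Section 4]{HSS}. As all our modifications are
fiberwise, we do not need their passage from block bundles to fiber bundles.
The effect of the handles on fundamental groups is a variant of the mitosis
of Baumslag, Dyer and Heller \cite{BDH}.

We turn to the positive results.

\begin{defn}
A manifold $B$ is a \emph{supermultiplicative base} if \eqref{eq:HK} holds
for every fiber bundle $F\to E\to B$.
\end{defn}

\begin{theorem}\label{bases}\leavevmode
\begin{itemize}
\item[a)] Hyperbolic manifolds, and all manifolds of dimension at most three,
are supermultiplicative bases.
\item[b)] If $B$ has negative sectional curvature and $\dim B\ge 2$, there is
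a constant $C(B)>0$ such that $\sv{E}\ge C(B)\cdot\sv{F}$ for every fiber
bundle $F\to E\to B$.
\end{itemize}
\end{theorem}

By Theorem \ref{technical} it is not enough that $B$ admit a map of degree
one onto a hyperbolic manifold. For the opposite phenomenon, total spaces of
positive simplicial volume over a base of simplicial volume zero, we refer to
Kastenholz and Reinhold \cite{KR}.

Neither the fiber nor the base in our examples is aspherical. We do not know
whether \eqref{eq:HK} holds for all bundles of aspherical manifolds.

\section{Bounded fundamental cycles and fiber bundles}\label{sec:bounded}

We write $\sv{\cdot}$ also for the $\ell^1$-seminorm on real singular
homology. The following standard facts will be used.

\begin{enumerate}
\item[(S1)] (Mapping theorem) A map between connected countable
CW-complexes which induces a surjection on fundamental groups with amenable
kernel preserves the $\ell^1$-seminorm of every homology class
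\cite{Gromov,Ivanov}.
\item[(S2)] (Duality) For each real homology class $\alpha$ there is a
singular cocycle $u$ with $|u(\sigma)|\le 1$ for all simplices $\sigma$ and
$\langle u,\alpha\rangle=\sv{\alpha}$. This follows from the Hahn--Banach
theorem.
\item[(S3)] In dimensions at least three the simplicial volume is additive
under connected sums \cite{Gromov}.
\item[(S4)] A hyperbolic $b$-manifold satisfies $\sv{B}=\vol(B)/v_b$, where
$v_b$ is the maximal volume of a geodesic simplex, possibly with ideal
vertices, in $\HH^b$ \cite{Gromov,Thurston}.
\item[(S5)] A $3$-manifold satisfies $\sv{B}=\sum_j\vol(M_j)/v_3$, where the
$M_j$ are the hyperbolic pieces in the torus decompositions of its prime
summands. This combines \cite{Soma} with Perelman's geometrization theorem,
see \cite{BBBMP}.
\end{enumerate}

Let $B$ be a manifold of dimension $b$, with fundamental group $Q$ and
universal cover $\widetilde B$. Given finitely many singular $b$-simplices
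$\tau_1,\dots,\tau_m$ in $\widetilde B$ and bounded functions
$a_i\colon Q\to\R$, we obtain a locally finite chain
\begin{equation}\label{eq:chain}
   y=\sum_{i=1}^m\;\sum_{q\in Q}a_i(q)\cdot q\tau_i .
\end{equation}
Such chains are familiar from uniformly finite homology \cite{BW}.

\begin{defn}
We call \eqref{eq:chain} a \emph{bounded fundamental cycle} if it is a cycle
which represents the fundamental class of $\widetilde B$ in locally finite
homology. Its \emph{weight} is $\sum_i\sup|a_i|$. We denote by $\nu(B)$ the
infimum of the weights of all bounded fundamental cycles.
\end{defn}

Taking the $a_i$ constant shows that $\nu(B)\le\sv{B}$. With $\nu(B)$ in
place of $\sv{B}$, the inequality \eqref{eq:HK} is always true.

\begin{prop}\label{lower}
Every fiber bundle $F\to E\to B$ satisfies $\sv{E}\ge\sv{F}\cdot\nu(B)$.
\end{prop}

\begin{proof}
We may assume that $\sv{F}>0$. Let $\hat p\colon\widehat E\to\widetilde B$ be
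the pull-back of the bundle, so that $\widehat E\to E$ is a regular covering
with group $Q$. Identify $F$ with the fiber of $\hat p$ over a point $x$. The
map $\pi_1F\to\pi_1\widehat E$ is onto, and its kernel is a quotient of the
abelian group $\pi_2\widetilde B$. By (S1) and (S2) there is an $f$-cocycle
$u$ on $\widehat E$, bounded by $1$, with $\langle u,[F]\rangle=\sv{F}$. We do
not require any invariance of $u$ under $Q$.

Let $\sum_ic_i\sigma_i$ be a fundamental cycle of $E$ and choose lifts
$\hat\sigma_i$ to $\widehat E$. Then $\hat z=\sum_{i,q}c_i\cdot q\hat\sigma_i$
is a locally finite fundamental cycle of $\widehat E$. Write $\sigma_i'$ for
the front $f$-face and $\sigma_i''$ for the back $b$-face of $\hat\sigma_i$.
Since $u$ is a cocycle,
\[
   y=\hat p_*(\hat z\cap u)
    =\sum_i\sum_{q\in Q}c_i\,u(q\sigma_i')\cdot q(\hat p\circ\sigma_i'')
\]
is a cycle. It has the form \eqref{eq:chain} with $\sup|a_i|\le|c_i|$.

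The locally finite homology class of $y$ is determined by its image in
$H_b(\widetilde B,\widetilde B\setminus x;\R)$. Choose a disc $D$ around $x$
and a trivialization of $\hat p$ over $D$. By excision, $\hat z$ determines
the class $\pm[F]\times[D]$ in the homology of $F\times(D,D\setminus x)$. The
cohomology class of $u$ on $F\times D$ is pulled back from $F$. Hence the
image of $y$ is $\pm\langle u,[F]\rangle\cdot[D]$.

It follows that $\pm y/\sv{F}$ is a bounded fundamental cycle, and therefore
$\sv{F}\cdot\nu(B)\le\sum_i|c_i|$.
\end{proof}

\section{Straightening and bases of dimension three}\label{sec:straight}

We now bound $\nu(B)$ from below, using Thurston's straightening of simplices
\cite{Thurston}. Because the coefficients in \eqref{eq:chain} are not
invariant, the volume form has to be cut off by a partition of unity.

\begin{prop}\label{negative}
If $B$ has negative sectional curvature and $b=\dim B\ge 2$, then $\nu(B)>0$.
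If $B$ is hyperbolic, then $\nu(B)=\sv{B}$.
\end{prop}

\begin{proof}
Geodesic straightening on $\widetilde B$ is a $Q$-equivariant chain map
$\str$ which is equivariantly chain homotopic to the identity. The volumes of
straight $b$-simplices have a finite upper bound $V$ by \cite{IY}, and in the
hyperbolic case we can take $V=v_b$.

Let $y$ be a bounded fundamental cycle. As it involves only finitely many
orbits of simplices, the chain homotopy takes $y$ to a locally finite chain.
So $\str y$ is again a locally finite fundamental cycle. Choose a smooth
compactly supported function $\chi\ge 0$ on $\widetilde B$ with
$\sum_q\chi\circ q=1$. Then
\[
  \vol(B)=\int_{\widetilde B}\chi\,d\!\vol
   =\sum_{i,q}a_i(q)\int_{\str\tau_i}(\chi\circ q)\,d\!\vol
   \;\le\; V\cdot\sum_i\sup|a_i| .
\]
Hence $\nu(B)\ge\vol(B)/V$. The second assertion follows from (S4).
\end{proof}

For a general $3$-manifold we straighten in all hyperbolic pieces at once. No
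constant is lost, because every simplex contributes to at most one lift of
one piece. This observation about trees is borrowed from the proof of the
additivity of simplicial volume in \cite{BBFIPP}.

\begin{prop}\label{three}
Every $3$-manifold $B$ satisfies $\nu(B)=\sv{B}$.
\end{prop}

\begin{proof}
Cut $B$ along disjoint spheres and tori which realize the prime decomposition
and the torus decompositions of the prime summands. The resulting open pieces
are $\pi_1$-injective. We call the components of their preimages in
$\widetilde B$ \emph{chambers}, and the components of the preimages of the
spheres and tori \emph{walls}. Chambers and walls are the vertices and edges
of a tree. In particular, for a chamber $P$ the components of
$\widetilde B\setminus P$ correspond to the walls adjacent to $P$.

Let $M_1,\dots,M_l$ be as in (S5). The open piece belonging to $M_j$ is the
complement of a finite set in $M_j$. We choose this identification so that it
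preserves orientations, takes collars of boundary spheres to punctured balls,
and takes collars of boundary tori to cusps, with collar lines going to
vertical geodesics. Pick a chamber $P_j$ over this piece and let
$Q_j\cong\pi_1M_j$ be its stabilizer. Then $P_j$ is identified with the
complement $U_j$ of a discrete subset of $\HH^3$.

We use the Klein model, in which $\overline{\HH}{}^3$ is the closed unit ball
in $\R^3$ and geodesic simplices are affine simplices. The identification
$P_j\cong U_j$ extends to a continuous $Q_j$-equivariant map
\[
   r_j\colon\widetilde B\to\overline{\HH}{}^3
\]
which is constant on each component of $\widetilde B\setminus P_j$. Its value
there is the puncture or the parabolic fixed point belonging to the wall.
Thus $r_j^{-1}(U_j)=P_j$. For a singular simplex $\sigma$ in $\widetilde B$,
let $\str_j\sigma$ be the affine simplex with the same vertices as
$r_j\circ\sigma$, and let $D_j(\sigma)$ be the convex hull of the image of
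$r_j\circ\sigma$.

Given $\epsilon>0$, choose smooth functions $\chi_j\ge 0$ with compact
support $L_j\subset U_j$ such that
\[
  \sum_{\gamma\in Q_j}\chi_j\circ\gamma\le 1,\qquad
  \int_{\HH^3}\chi_j\,d\!\vol\ge\vol(M_j)-\epsilon .
\]
We regard $\omega_j=\chi_j\,d\!\vol$ as a compactly supported $3$-form on
$\R^3$. Let $y$ be a bounded fundamental cycle as in \eqref{eq:chain}.

\smallskip
\emph{Step 1. Only finitely many of the sets $D_j(q\tau_i)$ meet $L_j$.}
If $q\tau_i$ misses $P_j$, then $D_j(q\tau_i)$ is a point outside $U_j$. Each
$\tau_i$ meets finitely many chambers, so the remaining simplices form
finitely many $Q_j$-orbits. It is therefore enough to consider the
$Q_j$-translates of a single simplex $\sigma$.

This simplex is compact and meets finitely many walls. By our choice of
collars, the part of its image under $r_j$ which lies in $\HH^3$ stays within
bounded distance of finitely many geodesic rays, running from a base point to
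parabolic fixed points. (If there are no such rays, it is bounded.) The same
is then true for $D_j(\sigma)\cap\HH^3$, since the convex hull of these rays
lies within bounded distance of their union and metric neighborhoods of
convex sets are convex. Each of the rays projects to a proper ray in $M_j$.
Hence only finitely many of its $Q_j$-translates come within a given distance
of $L_j$. This proves the claim.

\smallskip
\emph{Step 2. We have}
\begin{equation}\label{eq:degree}
   \sum_{i,q}a_i(q)\int_{\str_j(q\tau_i)}\omega_j=\int_{\HH^3}\omega_j .
\end{equation}
Let $y'$ be the finite subchain of $y$ consisting of the terms singled out in
Step 1. The other terms contribute zero to \eqref{eq:degree}. Since
$\partial y'=-\partial(y-y')$, every simplex $\rho$ of $\partial y'$
satisfies $D_j(\rho)\cap L_j=\emptyset$. The affine homotopy therefore shows
that $\str_jy'$ and $(r_j)_*y'$ are homologous cycles of the pair
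$(\R^3,\R^3\setminus L_j)$. The chain $y'$ represents the fundamental class
of $(\widetilde B,\widetilde B\setminus r_j^{-1}L_j)$, and $r_j$ is an
orientation preserving homeomorphism over $U_j$. So $\str_jy'$ represents the
fundamental class of $(\R^3,\R^3\setminus L_j)$, and \eqref{eq:degree}
follows.

\smallskip
\emph{Step 3. Every singular $3$-simplex $\tau$ in $\widetilde B$ satisfies}
\begin{equation}\label{eq:one}
   \sum_{j=1}^l\sum_{q\in Q}\Bigl|\int_{\str_j(q\tau)}\omega_j\Bigr|\le v_3 .
\end{equation}
Call a chamber $P$ \emph{central} if no two of the four vertices of $\tau$
lie in the same component of $\widetilde B\setminus P$. Suppose that
$P\ne P'$ are chambers. Let $H$ be the component of $\widetilde B\setminus P$
containing $P'$ and let $H'$ be the component of $\widetilde B\setminus P'$
containing $P$. Then $H\cup H'=\widetilde B$, so one of $H$ and $H'$ contains
two vertices of $\tau$. Hence there is at most one central chamber.

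Now split the sum in \eqref{eq:one} according to $j$ and the coset $Q_jq$.
Different pairs $(j,Q_jq)$ give different chambers $q^{-1}P_j$. By the
equivariance of $r_j$ and the choice of $\chi_j$, the contribution of such a
pair is at most the volume of $\str_j(q\tau)$. This volume is at most $v_3$,
and it is zero unless $q^{-1}P_j$ is central, for otherwise two vertices of
$\str_j(q\tau)$ coincide. This proves \eqref{eq:one}.

\smallskip
Summing \eqref{eq:degree} over $j$ and applying \eqref{eq:one} to each
$\tau_i$ we obtain
\[
   \sum_{j=1}^l\vol(M_j)-l\epsilon\;\le\; v_3\cdot\sum_i\sup|a_i| .
\]
As $\epsilon$ was arbitrary, (S5) gives $\sv{B}\le\nu(B)$.
\end{proof}

\section{Simplicial volume and scalar curvature of total spaces}

In this section we prove Theorems \ref{bases}, \ref{main} and \ref{psc},
taking Theorem \ref{technical} for granted.

\begin{proof}[Proof of Theorem \ref{bases}]
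Combine Proposition \ref{lower} with Propositions \ref{negative} and
\ref{three}. A manifold of dimension at most two is hyperbolic or has
simplicial volume zero, and in the latter case there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with b). The case $b\le 3$ is contained in Theorem \ref{bases}. For
$f\le 2$ we recall the argument of \cite{HK}. We may assume that $F$ is a
surface of genus at least two, so that $\sv{F}=2|\chi(F)|$. The Euler class
$e$ of the vertical tangent bundle of $p\colon E\to B$ is bounded, with norm
at most $1/2$, see \cite{Morita,HK}. For a cocycle $u$ as in (S2) with
$\alpha=[B]$ we get
\[
  |\chi(F)|\cdot\sv{B}=|\langle e\cup p^*u,[E]\rangle|\le\tfrac12\sv{E}.
\]

For a), let $Y$ and $Z$ be products of hyperbolic surfaces and hyperbolic
$3$-manifolds, of dimensions $f$ and $b$. They are spin and have positive
simplicial volume. Let $F\to E\to B$ be the bundle of Theorem
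\ref{technical}. Then $\sv{B}=\sv{Z}>0$, and $\sv{F}=\sv{Y}>0$ by (S3). By
property \eqref{item:bordism} the class $c_*[E]$ lies in the image of
$H_{f+b}(Z)=0$. Now (S1) gives $\sv{E}=\sv{c_*[E]}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{psc}]
Take $Y$ and $Z$ as in the preceding proof. Every oriented surface and every
oriented $3$-manifold has a spin structure which bounds, so we can assume
that $Y$ is a spin boundary. Apply the spin version of Theorem
\ref{technical}. The spin manifolds $F$ and $B$ map with degree one onto the
non-positively curved manifolds $Y$ and $Z$. Hence they are enlargeable
\cite[Section IV.5]{LM}.

By property \eqref{item:bordism}, the class $[E,c]\in\Omega^{\Spin}_{f+b}(K)$
is the product of $[Y]=0\in\Omega^{\Spin}_f$ with a class in
$\Omega_b^{\Spin}(K)$. So it vanishes, and it is represented by a round
sphere. The bordism theorem for positive scalar curvature
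\cite[Theorem 4.1]{RS}, a consequence of the surgery theorem of
Gromov--Lawson and Schoen--Yau, states the following. A connected spin
manifold $M$ of dimension $n\ge 5$ admits a metric of positive scalar
curvature if its class in $\Omega_n^{\Spin}(K(\pi_1M,1))$ is represented by
some manifold admitting such a metric. This applies to $E$.
\end{proof}

\section{Proof of Theorem \ref{technical}}

We write $\Omega_*$ for oriented bordism, or for spin bordism if $Z$ is spin.
Fix a point $*\in Y$. We first prove the filtration lemma which determines
the number of handles. Then we construct the base and the bundle, and finally
we compute the bordism class of the total space.

Number the factors of $Y^{k+1}$ by $0,\dots,k$. For $S\subset\{0,\dots,k\}$
let $\delta_S\colon Y\to Y^{k+1}$ be the map whose $i$-th component is the
identity for $i\in S$ and is constant with value $*$ for $i\notin S$. The
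following is a form of the classical fact that a high diagonal can be
compressed into the fat wedge.

\begin{lem}\label{filtration}
If $k\ge f$, then
\[
   \sum_{S\subset\{0,\dots,k\}}(-1)^{|S|}\,[Y,\delta_S]=0\in\Omega_f(Y^{k+1}).
\]
\end{lem}

\begin{proof}
Let $\delta$ be the diagonal of $Y^{k+1}$ and let
$p_i\colon Y^{k+1}\to Y^{k+1}$ replace the $i$-th coordinate by $*$. Up to
sign, the sum in question is the value on $[Y,\id]$ of the homomorphism
\[
   (1-p_{0*})\cdots(1-p_{k*})\circ\delta_*\colon
   \Omega_f(Y)\to\Omega_f(Y^{k+1}).
\]
We show that this homomorphism is zero. For this we may replace $Y$ by a
homotopy equivalent $f$-dimensional CW-complex whose only vertex is $*$.

Let $T_i\subset Y^{k+1}$ be the subcomplex where the $i$-th coordinate is
$*$, and put $R_m=T_0\cup\dots\cup T_m$. The images $\mathcal F_m$ of
$\Omega_f(R_m)$ in $\Omega_f(Y^{k+1})$ form a filtration
\[
   0=\mathcal F_{-1}\subset\mathcal F_0\subset\dots\subset\mathcal F_k .
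\]
Since $k+1>f$, the $f$-skeleton of $Y^{k+1}$ lies in $R_k$. By cellular
approximation the image of $\delta_*$ lies in $\mathcal F_k$. It remains to
see that
\[
   (1-p_{m*})\,\mathcal F_m\subset\mathcal F_{m-1}\qquad(0\le m\le k).
\]
For $m=0$ this holds because $p_0$ is the identity on $T_0$. For $m\ge1$ the
map $p_m$ retracts $R_{m-1}$ onto $R_{m-1}\cap T_m$. So the boundary map in
the Mayer--Vietoris sequence of $R_m=R_{m-1}\cup T_m$ vanishes, and
$\mathcal F_m$ is the sum of $\mathcal F_{m-1}$ and the image of
$\Omega_f(T_m)$. The operator $1-p_{m*}$ preserves the first of these
subgroups and annihilates the second.
\end{proof}

The base will parametrize $k$ framed points moving in $Y$. It has the
fundamental group of $Y^k\times Z$, but its fundamental class comes from $Z$
alone.

\begin{lem}\label{base}
There are a $b$-manifold $B$, spin if $Z$ is spin, and a smooth map
\[
   g=(s_1,\dots,s_k,t)\colon B\to Y^k\times Z
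\]
with the following properties.
\begin{itemize}
\item[(i)] The map $g$ induces an isomorphism of fundamental groups.
\item[(ii)] In $\Omega_b(Y^k\times Z)$ the class $[B,g]$ equals the class of
the inclusion $Z\to Y^k\times Z$, $z\mapsto(*,\dots,*,z)$.
\item[(iii)] For each $x\in B$ the points $*,s_1(x),\dots,s_k(x)$ are
distinct.
\item[(iv)] Each $s_i$ lifts to the principal $\Spin(f)$-bundle of $Y$.
\end{itemize}
\end{lem}

\begin{proof}
Let $X$ be the $2$-skeleton of a triangulation of $Y^k$. The points of $Y^k$
with two equal coordinates, or with one coordinate equal to $*$, form a
finite union of closed submanifolds of codimension $f\ge3$. By general
position the inclusion of $X$ is homotopic to a map $s\colon X\to Y^k$
avoiding them. This map is an isomorphism on fundamental groups.

Start with the inclusion $Z\to X\times Z$ at a point of $X$. By finitely many
$0$-surgeries over $X\times Z$ we make it surjective on fundamental groups.
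Since $\pi_1(X\times Z)$ is finitely presented, the kernel is then normally
generated by finitely many elements. Represent them by disjoint embedded
circles. These have trivial normal bundles, and in the spin case they have
framings for which the spin structure extends over the trace of the surgery.
Because $b\ge4$, surgery on the circles divides the fundamental group by
exactly their normal closure. We obtain a map $B\to X\times Z$ which is
bordant to the inclusion of $Z$ and is an isomorphism on fundamental groups.

Let $g$ be a close smooth approximation of the composite of this map with
$s\times\id_Z$. Then (i), (ii) and (iii) hold. Up to homotopy each $s_i$
factors through $X$. As $\Spin(f)$ is simply connected, every principal
$\Spin(f)$-bundle over a $2$-complex is trivial. This gives (iv).
\end{proof}

By (ii) the map $t\colon B\to Z$ has degree one. By (i) and (S1) we have
$\sv{B}=\sv{g_*[B]}$. By (ii) this equals $\sv{Z}$, since $Z$ is a retract of
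$Y^k\times Z$. This proves property \eqref{item:base}.

Next we construct the bundle. By (iii) and compactness there is a disc around
$*$ which misses the images of all $s_i$. Choose distinct points
$o_1,\dots,o_k\ne *$ in this disc. The trivial bundle $Y\times B\to B$ then
has $2k+1$ disjoint sections
\[
  \sigma_i(x)=(s_i(x),x),\qquad \tau_i(x)=(o_i,x),\qquad \tau(x)=(*,x),
\]
where $1\le i\le k$. We frame the vertical tangent bundle along $\sigma_i$ by
a smooth lift as in (iv), and along $\tau_i$ by a constant frame. The
exponential map of $Y$ turns these framings into disjoint fiberwise
embeddings of $D^f\times B$ around the $\sigma_i$ and $\tau_i$, all of which
miss $\tau$.

For each $i$ we attach a copy of $D^1\times D^f\times B$ to
$Y\times B\times\{1\}\subset Y\times B\times[0,1]$, using the embeddings
around $\sigma_i$ and $\tau_i$. The second of these is composed with a fixed
reflection of $D^f$, so that the orientation extends. After smoothing corners
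we obtain a bundle $W\to B$ whose fiber $W_x$ is the trace of $k$ oriented
$0$-surgeries on $Y$. It is a bordism from $Y\times B$ to the total space of
a smooth fiber bundle
\[
   F=Y\,\#\,k\,(S^1\times S^{f-1})\;\hookrightarrow\;E\;\to\;B .
\]
The section $\tau$ survives in $E$, which proves property
\eqref{item:section}. Our framings lift to the spin structure of $Y$, so this
spin structure extends to the vertical tangent bundle of $W$. Hence $W$ is a
spin bordism if $B$ is spin.

Up to homotopy $W_x$ arises from $F$ by attaching cells of dimension
$f\ge3$. So the pair $(W_x,F)$ is $2$-connected, and hence so is $(W,E)$. In
particular $\pi_1E\cong\pi_1W$, and the classifying map of $E$ extends to a
map $c\colon W\to K$. By (i) the map
\[
   \id_Y\times g\colon Y\times B\to Y^{k+1}\times Z
\]
is an isomorphism on fundamental groups. As $K$ is aspherical, there is
therefore a map
\[
   j\colon Y^{k+1}\times Z\to K\qquad\text{with}\qquad
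   j\circ(\id_Y\times g)\simeq c|_{Y\times B}.
\]
For $S\subset\{0,\dots,k\}$ put
$h_S=j\circ(\delta_S\times\id_Z)\colon Y\times Z\to K$. The bordism $W$ and
(ii) show that
\begin{equation}\label{eq:class}
   [E,c]=[Y\times B,\,j\circ(\id_Y\times g)]=[Y\times Z,\,h_{\{0\}}]
   \in\Omega_{f+b}(K).
\end{equation}
The handles enter through the next lemma.

\begin{lem}\label{slide}
For every non-empty $S\subset\{1,\dots,k\}$ the maps $h_S$ and
$h_{S\cup\{0\}}$ are homotopic.
\end{lem}

\begin{proof}
Choose $i\in S$ and define $\Delta_i,\iota\colon Y^k\times Z\to Y^{k+1}\times Z$
by
\begin{align*}
  \Delta_i(y_1,\dots,y_k,z)&=(y_i,y_1,\dots,y_k,z),\\
  \iota(y_1,\dots,y_k,z)&=(*,y_1,\dots,y_k,z).
\end{align*}
Then $\Delta_i\circ g=(\id_Y\times g)\circ\sigma_i$ and
$\iota\circ g=(\id_Y\times g)\circ\tau$.

As maps $B\to W$, the sections $\sigma_i$ and $\tau_i$ are homotopic along the
core of the $i$-th handle, and $\tau_i$ is homotopic to $\tau$. Composing
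with $c$ we get
\[
   j\circ\Delta_i\circ g\;\simeq\; j\circ\iota\circ g .
\]
By (i), the maps $j\circ\Delta_i$ and $j\circ\iota$ thus induce conjugate
homomorphisms on $\pi_1(Y^k\times Z)$. Since $K$ is aspherical, they are
homotopic as maps on the whole of $Y^k\times Z$.

Let $\delta'_S\colon Y\to Y^k$ consist of the last $k$ components of
$\delta_S$. Because $i\in S$ and $0\notin S$ we have
\[
   h_{S\cup\{0\}}=j\circ\Delta_i\circ(\delta_S'\times\id_Z),\qquad
   h_S=j\circ\iota\circ(\delta'_S\times\id_Z),
\]
and the lemma follows.
\end{proof}

Multiplying the relation of Lemma \ref{filtration} with $[Z,\id]$ and
applying $j_*$ we obtain
\[
   \sum_{S\subset\{0,\dots,k\}}(-1)^{|S|}\,[Y\times Z,\,h_S]=0
   \in\Omega_{f+b}(K).
\]
By Lemma \ref{slide} all terms cancel in pairs, except those for
$S=\emptyset$ and $S=\{0\}$. Together with \eqref{eq:class} this gives
\[
   [E,c]=[Y\times Z,\,h_\emptyset].
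\]
The map $h_\emptyset(y,z)=j(*,\dots,*,z)$ factors through $Z$. This is
property \eqref{item:bordism}, and the proof of Theorem \ref{technical} is
complete. \qed

\begin{rem}
The assumption $k\ge f$ was used only in Lemma \ref{filtration}. If $Y$ is a
rational homology sphere, the relation of that lemma holds in rational
homology already for $k=1$, and this suffices for $\sv{E}=0$. So for every
hyperbolic rational homology $3$-sphere $Y$ there is a $7$-dimensional
counterexample to \eqref{eq:HK} with fiber $Y\,\#\,(S^1\times S^2)$.
\end{rem}

\end{document}
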